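# Hamiltonicity below $4^{tw}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamiltonian Cycle can be solved in randomized time $O^*((2+\sqrt2)^{pw})$ on path decompositions, but the best bound on tree decompositions has been $O^*(4^{tw})$ since 2011. We give an algorithm with running time $O^*((2+\sqrt2)^{(\omega/2+\varepsilon)tw})$, where $\omega$ is the matrix multiplication exponent in characteristic two. This is $O^*(3.981^{tw})$ unconditionally, and it closes the gap between treewidth and pathwidth if $\omega=2$. The same bound holds for branchwidth, where we prove that it is the exact exponent of the bilinear complexity of a merge. A second method, which uses no fast matrix multiplication, also goes below $4^{tw}$, and goes below the bound $6^{tw}$ for directed graphs.

## 1. Introduction

Throughout, $\rho=2+\sqrt2$, and $\omega$ is the exponent of matrix multiplication over $\mathbb F_2$. The notation $O^*$ hides factors polynomial in the input size. A decomposition of the stated width is part of the input.

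### Previous results

The Cut&Count method of Cygan et al. [6] decides Hamiltonicity in randomized time $O^*(4^{tw})$ for undirected graphs and $O^*(6^{tw})$ for directed graphs. Pino, Bodlaender and van Rooij [9] adapted it to branch decompositions of undirected graphs, with time $O^*(4^{\omega\,bw/2})$.

Cygan, Kratsch and Nederlof [5] obtained $O^*(\rho^{pw})$ on path decompositions. They also showed that a smaller base would solve CNF-SAT with $N$ variables in time $O^*((2-\delta)^N)$. The obstacle to extending their bound to treewidth is the join node.

For *counting* Hamiltonian cycles, Włodarczyk [12] overcame the corresponding obstacle by reducing the join to matrix multiplication through Clifford algebras. His bound $O^*((2+2^\omega)^{tw})$ matches the pathwidth bound $O^*(6^{pw})$ of [3] if $\omega=2$.

For the decision problem, Björklund, Kaski, Koana and Nederlof [2] obtained $O^*(\rho^{(\sigma+\varepsilon)tw})$, where $\sigma$ is the exponent of a family of matchings connectivity tensors. A variant of the asymptotic rank conjecture would give $\sigma=1$. To my knowledge, no base below $4$ was known, either unconditionally or assuming $\omega=2$.

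We use the recent bound $\omega\le 9/4$. It was proved over $\mathbb C$ in [8] and over every field in [1, 7].

### New results

For distinct vertices $s,t$ of a graph $G$, define
$$
\mathcal P_{G,s,t}=\sum_{\gamma}\ \prod_{e\in E(\gamma)}z_e\prod_{v\notin V(\gamma)}w_v\ \in\ \mathbb F_2[z,w],
$$
where $\gamma$ ranges over the simple $s$–$t$ paths. We assume that $G$ has no isolated vertices.

**Theorem 1.** Fix $\varepsilon>0$. Given an undirected graph with $m$ edges and a branch decomposition of width $k$, one can evaluate $\mathcal P_{G,s,t}$ over any commutative $\mathbb F_2$-algebra with $O(\rho^{(\omega/2+\varepsilon)k}\,m)$ arithmetic operations.

**Corollary 2.** Given a tree or branch decomposition of width $k$ of an undirected graph, the following problems can be solved in time $O^*(\rho^{(\omega/2+\varepsilon)k})$, and hence in time $O^*(3.981^k)$:

- Hamiltonian Cycle and Path, Longest Cycle and Path, and TSP with polynomially bounded nonnegative integer weights, by Monte Carlo algorithms;
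- counting Hamiltonian cycles modulo 2, deterministically.

The next theorem shows that the exponent is exact for the underlying merge operation. Take disjoint sets $X,Y,Z,S$ and distinct vertices $s,t$ in their union. The *merge tensor* over $\mathbb F_2$ is indexed by triples of graphs $G_1,G_2,G_3$ on the vertex sets
$$
X\cup Y\cup S,\qquad Y\cup Z\cup S,\qquad X\cup Z\cup S .
$$
Its entry is $1$ exactly when their multigraph union is a Hamiltonian $s$–$t$ path. Let $\mathsf R(k)$ be the largest rank of a merge tensor whose three vertex sets have size at most $k$.

**Theorem 3.** $\mathsf R(k)=\rho^{(\omega/2+o(1))k}$. In particular, $\mathsf R(k)=\rho^{k+o(k)}$ if and only if $\omega=2$.

**Theorem 4.** There is a constant $c<6$ such that the directed versions of the problems in Corollary 2 can be solved in time $O^*(c^{tw})$. The same method gives a base below $4$ for undirected graphs without using fast matrix multiplication.

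### Method

The proof of Theorem 1 has two ingredients.

1. A six-point relation compresses any block of $L$ boundary vertices from $4^L$ dimensions to $O(\rho^L)$. The compression is valid at every stage of any computation built from gluing paths.
2. An identity on a weighted four-cycle turns a join into a matrix product *using only such gluings*. The matrices can therefore be compressed too.

The first ingredient is an operator form of the rank bound of [5]. Its relation is the three-strand Jones–Wenzl projector at loop value zero, and a related blockwise factorization appears in [2]. The second follows Włodarczyk's idea of deforming the join into a matrix algebra, here through a version of the normal-ordered product of fermionic operators. We prove both from scratch.

## 2. An algebra of paths

For a finite set $U$ of *sites*, let
$$
A_U=\mathbb F_2[x_u,y_u:u\in U]\big/(x_u^2,\ y_u^2:u\in U).
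$$
Thus $A_{U\sqcup W}=A_U\otimes A_W$, and we regard $A_U$ as a subalgebra of $A_{U\sqcup W}$. A monomial has *degree* $0$, $1$ or $2$ at each site. Its *charge* is its number of $x$-variables minus its number of $y$-variables. Put
$$
\ell_u=x_uy_u,\qquad \ell_W=\prod_{u\in W}\ell_u,\qquad e_{uv}=x_uy_v+y_ux_v\quad(u\ne v).
$$
Let $\int_W:A_{U\sqcup W}\to A_U$ be the $A_U$-linear map that extracts the coefficient of $\ell_W$. We write $f[u\to v]$ for the substitution $x_u\mapsto x_v$, $y_u\mapsto y_v$. We freely extend scalars to a commutative $\mathbb F_2$-algebra.

For distinct sites $u,v,v'$, direct expansion gives
$$
e_{uv}e_{vv'}=\ell_ve_{uv'},\qquad e_{uv}^2=0,\qquad x_ue_{uv}=\ell_ux_v,\qquad y_ue_{uv}=\ell_uy_v. \tag{1}
$$
So the product of the $e$'s along a path from $u$ to $v$ is $e_{uv}\ell_W$, where $W$ is the set of inner vertices. The product around a cycle is zero. Also, if $f$ has degree one at $u$ and does not involve $v$, then
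$$
\int_u e_{uv}f=f[u\to v]. \tag{2}
$$

**Lemma 5.** Let $\mu_s=x_s$, $\mu_t=y_t$, and $\mu_v=1+w_v\ell_v$ for all other vertices $v$. Then
$$
\mathcal P_{G,s,t}=\int_{V(G)}\ \prod_{v\in V(G)}\mu_v\prod_{uv\in E(G)}(1+z_{uv}e_{uv}).
$$

*Proof.* Expand the product. A term contributes only if it has degree two at every site. Then $s$ and $t$ each meet one chosen edge. Every other vertex either meets two chosen edges, or meets none and contributes $w_v\ell_v$.

The chosen edges therefore form an $s$–$t$ path and possibly some cycles. A cycle makes the term vanish. Without cycles, the term contributes the monomial of the path, since $x_se_{st}y_t=\ell_s\ell_t$. ∎

## 3. Compression

### 3.1 A negligible element

On six distinct sites, named $1,\dots,6$, define
$$
\theta=e_{16}e_{25}e_{34}+e_{12}e_{36}e_{45}+e_{14}e_{23}e_{56}.
$$

**Lemma 6.** $\theta e_{uv}=0$ for all distinct $u,v\in\{1,\dots,6\}$.

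*Proof.* For $C\subseteq\{1,\dots,6\}$ put $m_C=\prod_{u\in C}x_u\prod_{u\notin C}y_u$. Each term of $\theta$ corresponds to a perfect matching. It equals the sum of $m_C$ over the eight sets $C$ that contain exactly one end of each matching edge.

Any two of the three matchings form a six-cycle with colour classes $\{1,3,5\}$ and $\{2,4,6\}$. So these two sets occur three times each, and the other 18 occurrences are distinct. Since $\binom63=20$, we get $\theta=\sum_{|C|=3}m_C$.

Monomials containing $x_ux_v$ or $y_uy_v$ are annihilated by $e_{uv}$. The remaining ones pair up into multiples of $e_{uv}$, and $e_{uv}^2=0$. ∎

A *word with $j$ sources* is a product of any number of factors $e_{uv}$ and $\ell_u$ and of exactly $j$ single variables, called its sources. Define subspaces $I_U^j\subseteq B_U^j\subseteq A_U$ by
$$
B_U^j=\operatorname{span}\Big\{\int_W b\Big\},\qquad I_U^j=\operatorname{span}\Big\{\int_W\theta\, b\Big\}.
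$$
Here $W$ is any finite set disjoint from $U$, $b$ is any word on $U\sqcup W$ with $j$ sources, and $\theta$ is placed on any six distinct sites of $U\sqcup W$. Over a larger scalar ring we use the scalar extensions of these spaces.

**Lemma 7.**

1. $B^i_UB^j_U\subseteq B^{i+j}_U$ and $I^i_UB^j_U\subseteq I^{i+j}_U$.
2. The families $B^j$ and $I^j$ are preserved by adding sites, renaming sites bijectively, integrating out sites, and projecting onto a given degree at a site.
3. $I^2_\emptyset=0$.

*Proof.* For part 1, rename the integrated sites of the two factors so that they are disjoint. Part 2 follows from the definition, because each spanning element is homogeneous at every site.

For part 3, suppose $\int_W\theta b\ne0$, where $b$ has two sources. Then $b$ has degree one at the six sites of $\theta$ and degree two at all other sites. The factors $e_{uv}$ of $b$ form a multigraph of maximum degree at most two.

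Each of the six sites either carries a source or is an end of a path component. The other end of such a path either carries a source or is another of the six sites. There are only two sources, so some path joins two of the six sites, say $u$ and $v$. By (1), $b$ is a multiple of $e_{uv}$. Lemma 6 gives $\theta b=0$, a contradiction. ∎

Write $f\equiv g$ if $f,g\in B^j_U$ and $f-g\in I^j_U$; the value of $j$ will be clear from context. By Lemma 7, this congruence respects products and integration, and it is equality when $U=\emptyset$ and $j=2$. So when we evaluate the formula of Lemma 5, we may replace any intermediate result by a congruent one.

### 3.2 Compressing a block

Let $\Phi:A_K\to A_{K'}$ be linear, and extend it by the identity on an arbitrary set of further sites. Call $\Phi$ *admissible* if every such extension maps $B^j$ into $B^j$ and $I^j$ into $I^j$, for all $j$. Call $\Phi$ *null* if every such extension maps $B^j$ into $I^j$, for all $j$.

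The operations of Lemma 7(2) are admissible, as is multiplication by $e_{uv}$ or $\ell_u$. Multiplication by $\theta$ is null. Both classes are closed under sums. A composition of admissible maps is admissible, and it is null if one of its factors is null.

**Lemma 8.** For every finite ordered set $K$ there is a linear map $\pi_K:A_K\to A_K$, computable in time $2^{O(|K|)}$, such that:

1. $\pi_K-\mathrm{id}$ is null;
2. $\operatorname{rank}\pi_K\le2\rho^{|K|}$;
3. $\pi_K$ preserves the charge and the degree at each site, and it kills every monomial whose charge lies outside $[-2,2]$.

*Proof.* For $P\subseteq K$, let $V_P\subseteq A_P$ be spanned by the monomials of degree one at every site of $P$. Let $\Pi_P$ be the projection onto $V_P$, which is admissible. We construct maps $\sigma_P=\Pi_P\sigma_P\Pi_P$ such that:

- $\sigma_P-\Pi_P$ is null;
- $\operatorname{rank}\sigma_P\le 2\cdot 2^{|P|/2}$;
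- $\sigma_P$ preserves charge and kills all charges outside $[-2,2]$.

If $|P|\le2$, take $\sigma_P=\Pi_P$. Otherwise call the first three sites of $P$ $1,2,3$. Put $P_1=P\setminus\{1,2\}$ and $P_2=P\setminus\{2,3\}$. Define admissible, charge-preserving maps $\alpha_i:A_P\to A_{P_i}$ and $\beta_i:A_{P_i}\to A_P$ by
$$
\alpha_1f=\int_{1,2}e_{12}\,\Pi_Pf,\qquad \beta_1g=e_{23}\cdot g[3\to1],
$$
$$
\alpha_2f=\int_{2,3}e_{23}\,\Pi_Pf,\qquad \beta_2g=e_{12}\cdot g[1\to3].
$$
The image of $\alpha_i$ lies in $V_{P_i}$, and $\beta_i$ maps $V_{P_i}$ into $V_P$.

Take new sites $4,5,6$. The map
$$
f\longmapsto\Big(\int_{1,2,3}\theta\cdot\Pi_Pf\Big)[6\to1,\ 5\to2,\ 4\to3]
$$
is null. By (2), the three terms of $\theta$ contribute $\Pi_P$, $\beta_1\alpha_1$ and $\beta_2\alpha_2$, in this order. Hence $\Pi_P+\beta_1\alpha_1+\beta_2\alpha_2$ is null. Set
$$
\sigma_P=\beta_1\sigma_{P_1}\alpha_1+\beta_2\sigma_{P_2}\alpha_2.
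$$
By induction, $\sigma_P-\Pi_P$ is null, the rank is at most $2\cdot 2\cdot2^{(|P|-2)/2}=2\cdot2^{|P|/2}$, and the charge conditions hold.

Now $A_K=\bigoplus\ell_TV_P$, where the sum runs over disjoint $P,T\subseteq K$. Define $\pi_K(\ell_Tf)=\ell_T\,\sigma_Pf$ for $f\in V_P$. The map that extracts $f$ from the component $\ell_Tf$ is admissible: project onto the right degrees, multiply by $\ell_{K\setminus(P\cup T)}$, and integrate over $K\setminus P$. So $\pi_K-\mathrm{id}$ is a sum of null maps. Property 3 is inherited from the maps $\sigma_P$. Finally,
$$
\operatorname{rank}\pi_K\le\sum_{P\subseteq K}2^{|K|-|P|}\cdot2\cdot2^{|P|/2}=2\rho^{|K|}.
$$
The construction uses $2^{O(|K|)}$ matrices of size $2^{O(|K|)}$. ∎

### 3.3 Tables

Fix the width $k\ge1$. A *layout* of a set $U$ with $|U|\le k+1$ is a partition into $O(\sqrt k)$ ordered blocks of size $O(\sqrt k)$. The constants are absolute, because every merge below chooses its layouts afresh.

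A *table* is an element of $\bigotimes_K\operatorname{im}\pi_K$, where $K$ ranges over the blocks. We store its coordinates in a product basis. By Lemma 8 there are at most $2^{O(\sqrt k)}\rho^{|U|}$ of them. A table *represents* $f\in B_U^j$ if it is congruent to $f$.

**Lemma 9.** Given a table representing $f$, each of the following can be computed with $2^{O(\sqrt k)}\rho^k$ linear operations:

1. a table representing $\Phi f$, where $\Phi$ has at most two input sites and at most two output sites, and is either a scalar combination of admissible maps or multiplication by a single variable;
2. a table representing $f$ in any other layout.

*Proof.* For part 1, expand the at most two affected blocks in the monomial basis, apply $\Phi$, and apply $\pi_K$ to each resulting block $K$. This is one matrix of size $2^{O(\sqrt k)}$ acting on at most two tensor factors. The result is congruent to $\Phi f$ by Lemmas 7 and 8.

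For part 2, number the old blocks $K_i$ and the new blocks $K_i'$, padding with empty blocks. Move the sites one at a time from their old block to their new block, expanding and recompressing as in part 1. The $i$-th block always lies within $K_i\cup K'_i$, so all intermediate partitions are layouts. Finally, recompress each block in its new order. There are $O(k)$ steps. ∎

## 4. A merge is one matrix product

Let $\lambda$ be a scalar indeterminate, and put
$$
\kappa_{uv}=(1+\lambda x_uy_v)(1+\lambda y_ux_v)=1+\lambda e_{uv}+\lambda^2\ell_u\ell_v.
$$
The second expression shows that multiplication by $\kappa_{uv}$ is a scalar combination of admissible maps.

**Lemma 10 (four-cycle identity).** Let $q,p,q',p'$ be distinct sites. The product $\kappa_{qp}\kappa_{qp'}\kappa_{q'p'}\kappa_{q'p}$ has degree two in $\lambda$. Its leading coefficient $\Delta$ satisfies
$$
\int_{q',p'}\Delta\,\phi=\phi[q'\to q,\ p'\to p]
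$$
for every $\phi$, including those that involve $q$ and $p$.

*Proof.* Let $a,a',b,b'$ be commuting elements of square zero. In characteristic two, $(b+b')^2=0$. Therefore
$$
\begin{aligned}
&(1+\lambda ab)(1+\lambda ab')(1+\lambda a'b)(1+\lambda a'b')\\
&\qquad=\big(1+\lambda a(b+b')\big)\big(1+\lambda a'(b+b')\big)=1+\lambda(a+a')(b+b').
\end{aligned}
$$
Applying this twice, the product of the four $\kappa$'s equals
$$
\big(1+\lambda(x_q+x_{q'})(y_p+y_{p'})\big)\big(1+\lambda(y_q+y_{q'})(x_p+x_{p'})\big).
$$
Its leading coefficient is $\Delta=\Delta_q\Delta_p$, where $\Delta_u=(x_u+x_{u'})(y_u+y_{u'})$.

The map $\phi\mapsto\int_{u'}\Delta_u\phi$ is linear over all variables at sites other than $u'$. It sends $1,x_{u'},y_{u'},\ell_{u'}$ to $1,x_u,y_u,\ell_u$, respectively. So it is the substitution $[u'\to u]$. ∎

**Proposition 11.** Let $X,Y,Z,S$ be disjoint, and suppose that $X\cup Y\cup S$, $Y\cup Z\cup S$ and $X\cup Z\cup S$ each have size at most $k$. Given tables representing $f\in B^i_{X\cup Y\cup S}$ and $g\in B^j_{Y\cup Z\cup S}$, a bilinear algorithm computes a table representing $\int_Yfg$ with $O(\rho^{(\omega/2+\varepsilon)k})$ operations.

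*Proof.* If $|S|$ is odd, add to $S$ a dummy site $u$ on which $f$ and $g$ do not depend. Remove it at the end by applying $\phi\mapsto\int_u\ell_u\phi$. The three sets now have size at most $k+1$.

Split $S$ into $Q=\{q_1,\dots,q_r\}$ and $P=\{p_1,\dots,p_r\}$, and take new copies $Q'$ and $P'$. Put
$$
U_1=X\cup Q,\qquad U_2=Y\cup P',\qquad U_3=Z\cup P.
$$
Any two of these sets together have at most $k+1$ elements. Define
$$
\begin{aligned}
\hat f&=f[P\to P']\prod_{a=1}^r\kappa_{q_ap'_a}&&\text{on }U_1\cup U_2,\\
\hat g&=\int_{Q'}g[Q\to Q']\prod_{a=1}^r\kappa_{q'_ap_a}\kappa_{q'_ap'_a}&&\text{on }U_2\cup U_3,\\
\hat h&=\Big(\prod_{a=1}^r\kappa_{q_ap_a}\Big)\int_{U_2}\hat f\,\hat g&&\text{on }U_1\cup U_3.
\end{aligned}
$$
For each $a$, the expression for $\hat h$ contains exactly the four factors of Lemma 10. Their product has degree two in $\lambda$, so the coefficient of $\lambda^{2r}$ takes the leading coefficient for every $a$. Hence
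$$
[\lambda^{2r}]\,\hat h=\int_Yfg. \tag{3}
$$

We compute a table representing $\hat h$ with scalars taken modulo $\lambda^{2r+1}$. This multiplies the operation count by $O(k^2)$.

*Step 1: prepare the factors.* Tables representing $\hat f$ and $\hat g$ each take $r$ applications of Lemma 9(1). For $\hat g$, the $a$-th map is
$$
\phi\mapsto\int_{q'_a}\kappa_{q'_ap_a}\kappa_{q'_ap'_a}\phi .
$$
It has input sites $q'_a,p_a$ and output sites $p'_a,p_a$, so the number of sites does not grow.

*Step 2: arrange them as matrices.* Split each $U_\nu$ into $O(\sqrt k)$ blocks of size at most $\lceil\sqrt k\rceil$. Let $N_\nu\subseteq A_{U_\nu}$ be the corresponding table space, and let $d_\nu$ be its dimension. The product of any two of $d_1,d_2,d_3$ is at most some $M=2^{O(\sqrt k)}\rho^k$.

By Lemma 9(2), we obtain tables $F\in N_1\otimes N_2$ and $F'\in N_2\otimes N_3$ with $F\equiv\hat f$ and $F'\equiv\hat g$. By Lemma 7,
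$$
\int_{U_2}FF'\equiv\int_{U_2}\hat f\hat g.
$$
The left side lies in $N_1\otimes N_3$. Its coordinate matrix is $F\,\Gamma F'$, where $\Gamma$ is the Gram matrix of the form $(\phi,\psi)\mapsto\int_{U_2}\phi\psi$ on $N_2$. The matrix $\Gamma$ is a Kronecker product over the blocks of $U_2$. So $F\Gamma$ can be computed one block at a time with $2^{O(\sqrt k)}\rho^k$ operations.

*Step 3: multiply.* It remains to multiply a $d_1\times d_2$ matrix by a $d_2\times d_3$ matrix. Sort the dimensions as $d\le d'\le d''$. Then $d'd''\le M$ and $d\le\sqrt M$. Cut the matrices into $d\times d$ blocks and use a bilinear algorithm over $\mathbb F_2$ of exponent $\omega+\varepsilon$, which is valid over every $\mathbb F_2$-algebra. The cost is
$$
O\big(d'd''\,d^{\,\omega+\varepsilon-2}\big)=O\big(M^{(\omega+\varepsilon)/2}\big).
$$

*Step 4: extract the answer.* Multiply by the factors $\kappa_{q_ap_a}$ using Lemma 9(1), and take the coefficient of $\lambda^{2r}$ in every coordinate. The spaces $B^{i+j}$ and $I^{i+j}$ are defined over $\mathbb F_2$, so taking coefficients preserves congruence. By (3), the result represents $\int_Yfg$.

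The total cost is $2^{O(\sqrt k)}\rho^{(\omega+\varepsilon)k/2}=O(\rho^{(\omega/2+\varepsilon)k})$. All steps other than the matrix product are linear. ∎

### Proof of Theorem 1

Root the branch decomposition, so that it is a binary tree whose leaves are the edges of $G$. For a node $a$, let $E_a$ be the set of edges below it. Let $\partial_a$ be the set of vertices that meet both $E_a$ and its complement, so $|\partial_a|\le k$. Let $W_a$ be the set of vertices all of whose edges lie in $E_a$. Define
$$
f_a=\int_{W_a}\prod_{v\in W_a}\mu_v\prod_{uv\in E_a}(1+z_{uv}e_{uv})\ \in\ B_{\partial_a}^{|W_a\cap\{s,t\}|}.
$$

We compute a table representing each $f_a$ from the leaves upwards. A leaf has at most two sites and is handled directly.

Suppose that $a$ has children $b$ and $c$. Put
$$
X=\partial_b\setminus\partial_c,\quad Z=\partial_c\setminus\partial_b,\quad S=\partial_a\cap\partial_b\cap\partial_c,\quad Y=(\partial_b\cap\partial_c)\setminus\partial_a.
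$$
Then $\partial_b,\partial_c,\partial_a$ are the three sets in Proposition 11, and $W_a=W_b\sqcup W_c\sqcup Y$. Hence
$$
f_a=\int_Y\Big(f_b\prod_{v\in Y}\mu_v\Big)f_c .
$$
Apply Lemma 9(1) for each $\mu_v$, and then Proposition 11.

At the root there are no sites and two sources. By Lemmas 7(3) and 5, the computed scalar equals $\mathcal P_{G,s,t}$. The tree has $O(m)$ nodes. ∎

### Proof of Corollary 2

A tree decomposition of width $k$ yields a branch decomposition of width at most $k+1$ in polynomial time [10].

Let $n=|V(G)|$, and let $c(e)$ be the edge weights. Choose $r_e$ independently and uniformly from a field of characteristic two whose size is polynomial and at least $3n$. Evaluate $\mathcal P_{G,s,t}$ at $z_e=r_e\xi^{c(e)}$ and $w_v=\eta$. Work with polynomials in $\xi,\eta$, truncated above the degrees $\sum_ec(e)$ and $n$. Each ring operation takes polynomial time.

The coefficient of $\xi^C\eta^i$ is a polynomial of degree less than $n$ in the $r_e$. It has a distinct monomial for each $s$–$t$ path of weight $C$ that misses exactly $i$ vertices. If there is no such path, the coefficient is zero. Otherwise, by the Schwartz–Zippel lemma, it is nonzero with probability at least $2/3$. Cycles through an edge $st$ correspond to $s$–$t$ paths avoiding that edge, so for cycles we set $z_{st}=0$. Trying all pairs $s,t$ solves the listed decision and optimization problems.

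For parity, fix a vertex $s$ with edges $st_1,\dots,st_d$. The Hamiltonian cycles whose first edge in this list is $st_i$ correspond bijectively to the Hamiltonian $s$–$t_i$ paths avoiding $st_1,\dots,st_i$. Their parity is one evaluation over $\mathbb F_2$, with $w=0$ and $z_e\in\{0,1\}$.

Finally, $\omega\le9/4$ gives $\rho^{\omega/2}\le\rho^{9/8}=3.9806\ldots<3.981$. ∎

## 5. The exact rank of a merge: proof of Theorem 3

**Upper bound.** Put $f_\nu=\prod_{uv\in E(G_\nu)}e_{uv}$ for $\nu=1,2,3$. Multiply $x_s$ into one fixed factor whose vertex set contains $s$, and do the same with $y_t$. As in Lemma 5, the tensor entry is the integral of $f_1f_2f_3$ over all sites.

Compress $f_1$ and $f_2$ blockwise and apply Proposition 11 to obtain $h\equiv\int_Yf_1f_2$. By Lemma 7, the entry equals $\int_{X\cup Z\cup S}hf_3$. Each multiplication in the bilinear algorithm thus contributes a product of a function of $G_1$, a function of $G_2$ and a function of $G_3$. So the rank is $O(\rho^{(\omega/2+\varepsilon)k})$ for every $\varepsilon>0$.

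**Lower bound.** We use the following result of [5]. On $2r+2$ points there are two lists of $2^r$ perfect matchings such that the $i$-th matching of the first list and the $j$-th of the second form a Hamiltonian cycle exactly when $i=j$.

Take a set $\{a,b\}\sqcup U$ of size $\lfloor k/2\rfloor$, and put $d=|U|$. Consider triples $(P,T,i)$ where $P,T\subseteq U$ are disjoint, $|P|$ is odd, and $1\le i\le2^{(|P|-1)/2}$. Their number is
$$
N=\frac{(2+\sqrt2)^d-(2-\sqrt2)^d}{2\sqrt2}=\Omega(\rho^{k/2}).
$$
For each $P$, fix the two lists on $P$ plus one extra point. Define two graphs for each triple:

- $H_{P,T,i}$ is the $i$-th matching of the first list, with the extra point named $a$ and its edge subdivided by the vertices of $T$.
- $H'_{P,T,i}$ is the $i$-th matching of the second list, with the extra point named $b$ and its edge subdivided by the vertices of $U\setminus(P\cup T)$.

For triples $\alpha,\alpha'$, the union $H_\alpha\cup H'_{\alpha'}$ has degree two throughout $U$ only if the triples have the same $P$ and $T$. By the choice of the lists, it is a Hamiltonian $a$–$b$ path exactly when $\alpha=\alpha'$.

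Let $X,Y,Z$ be three copies of $\{a,b\}\sqcup U$. Put $S=\emptyset$, $s=a^X$ and $t=b^Z$. Restrict the merge tensor to the graphs
$$
G_1=H^X_\alpha\cup\{b^Xa^Y\}\cup H'^{\,Y}_{\beta'},\qquad
G_2=H^Y_\beta\cup\{b^Ya^Z\}\cup H'^{\,Z}_{\gamma'},\qquad
G_3=H^Z_\gamma\cup H'^{\,X}_{\alpha'}.
$$
Only the two displayed edges run between different copies. So the union is a Hamiltonian $s$–$t$ path exactly when $\alpha=\alpha'$, $\beta=\beta'$ and $\gamma=\gamma'$. This is the tensor of $N\times N$ matrix multiplication. Its rank is at least $N^\omega$ [4, Chapter 15], which is $\Omega(\rho^{\omega k/2})$. ∎

## 6. Directed graphs: proof of Theorem 4

Here we use compression differently. It removes all large charges, which leaves room for an independent scalar product inside the usual join. Discarding that product lowers the asymptotic rank.

For a bilinear map $J$, let $\widetilde R(J)=\lim_h \operatorname{rank}(J^{\otimes h})^{1/h}$ be its asymptotic rank. Let $\langle1\rangle$ denote scalar multiplication. We use two standard facts, valid over every field.

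- Asymptotic rank is monotone under restriction and is at most border rank [4, 7].
- $\widetilde R(J\oplus\langle1\rangle)=\widetilde R(J)+1$. Indeed, by Strassen's duality theorem [11], $\widetilde R$ is the pointwise maximum of functionals that are additive under direct sums and equal to $1$ on $\langle1\rangle$.

We work over $\mathbb F_{16}$ and its commutative algebras. By the proof of Corollary 2, it suffices to evaluate $\mathcal P_{G,s,t}$, now summed over directed paths.

### The dynamic program

For each site $u$, adjoin to the *scalars* two commuting markers $\iota_u,o_u$ of square zero. They record an incoming and an outgoing arc. The elements
$$
1,\quad \iota_ux_u,\quad \iota_uy_u,\quad o_ux_u,\quad o_uy_u,\quad \iota_uo_u\ell_u
$$
span a six-dimensional algebra $D$. Let $\int'_u$ extract the coefficient of $\iota_uo_u\ell_u$. Then
$$
\mathcal P_{G,s,t}=\int'_{V(G)}(\iota_sx_s)(o_ty_t)\prod_{v\ne s,t}(1+w_v\iota_vo_v\ell_v)\prod_{(u,v)\in E(G)}(1+z_{uv}\,o_u\iota_ve_{uv}). \tag{4}
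$$
To see this, note that the markers force the chosen arcs to form a directed $s$–$t$ path and some directed cycles. The cycles vanish as in Lemma 5.

Every factor of (4) lies in a tensor power of $D$. Since the markers are scalars, Lemmas 7 and 8 still apply, and $\int'$ preserves congruence. Since $\pi_K$ preserves the degree at each site, it maps $D^{\otimes K}$ into itself.

Take a nice tree decomposition of width $k$ with introduce-edge nodes [6]. Colour the vertices with $k+1$ colours so that vertices in a common bag get different colours. Use the colours as sites: in each bag, a colour stands for the vertex of that colour, and an unused colour has degree zero. Add unused colours if necessary, and group the sites into $r=k/10+O(1)$ blocks of ten.

Let $\mathcal N\subset D^{\otimes10}$ be spanned by the basis monomials of charge in $[-2,2]$. Then $\dim\mathcal N\le6^{10}-1$. The compression map $\pi$ of a block sends $D^{\otimes10}$ into $\mathcal N$.

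For each node, take the product of the factors of (4) that belong to arcs introduced and vertices forgotten in its subtree, and integrate out the forgotten vertices. We store an element of $\mathcal N^{\otimes r}$ congruent to this value.

- A leaf stores $1$, and introducing a vertex changes nothing.
- Introducing an arc multiplies by its factor. Forgetting $v$ multiplies by its factor and applies $\int'_v$. In both cases we then apply $\pi$ to the at most two affected blocks. The cost is $O((\dim\mathcal N)^r)$.
- A join computes $\pi^{\otimes r}(fg)=J^{\otimes r}(f,g)$, where $J:\mathcal N\times\mathcal N\to\mathcal N$ is the fixed bilinear map $J(f,g)=\pi(fg)$.

By Lemma 7(3), the value at the root is exactly (4).

### The cost of a join

**Lemma 12.** $\widetilde R(J)\le6^{10}-1$.

*Proof.* We first show that multiplication in $D$ has border rank at most six. The polynomial $T^6-T$ has six distinct roots in $\mathbb F_{16}$, so multiplication in $\mathbb F_{16}[T]/(T^6-T)$ has rank six. For a parameter $\delta$, use the basis
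$$
1,\quad\delta T,\quad\delta T^2,\quad\delta T^3,\quad\delta T^4,\quad\delta^2T^5.
$$
The structure constants are polynomials in $\delta$. At $\delta=0$, the only nonzero products not involving $1$ are $(\delta T^i)(\delta T^{5-i})=\delta^2T^5$. This is the multiplication table of $D$, with its basis in the order listed above. Hence multiplication in $D^{\otimes10}$ has asymptotic rank at most $6^{10}$.

Number the sites of a block $1,\dots,10$, and put
$$
a=\prod_{u=1}^5\iota_ux_u,\qquad b=\prod_{u=6}^{10}\iota_ux_u.
$$
For $f,g\in\mathcal N$ and scalars $\alpha,\beta$,
$$
(f+\alpha a)(g+\beta b)=fg+(\alpha ag+\beta fb)+\alpha\beta\,ab.
$$
The three parts on the right have charges in $[-4,4]$, in $[3,7]$, and equal to $10$, respectively. By Lemma 8(3), applying $\pi$ to this product gives $\pi(fg)=J(f,g)$. Extracting the coefficient of the monomial $ab$ gives $\alpha\beta$.

Thus $J\oplus\langle1\rangle$ is a restriction of multiplication in $D^{\otimes10}$, and $\widetilde R(J)+1\le6^{10}$. ∎

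Put $C=6^{10}-\tfrac12$. By Lemma 12, there is a constant $h$ with $\operatorname{rank}(J^{\otimes h})\le C^h$. Fix such a decomposition, pad $r$ to a multiple of $h$, and apply the decomposition recursively. Since $\dim\mathcal N<C$, this evaluates $J^{\otimes r}$ with $O(rC^r)$ operations. The directed bound follows with $c=C^{1/10}<6$.

For undirected graphs, omit the markers and replace $D$ by $A_{\{u\}}$. This algebra is the limit of $\mathbb F_{16}[T]/(T^4-T)\cong\mathbb F_{16}^4$ in the basis $1,\delta T,\delta T^2,\delta^2T^3$. The same proof gives the base $(4^{10}-\tfrac12)^{1/10}<4$. ∎

## 7. What remains open

We have not obtained $O^*((2+\sqrt2+\varepsilon)^{tw})$ unconditionally. Theorem 3 shows that a bilinear merge of this cost for branch decompositions would prove $\omega=2$. However, its hard instances have $S=\emptyset$, while a full-width join in a tree decomposition has $X=Y=Z=\emptyset$. Such joins could still be cheaper.

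The saving in Theorem 4 is tiny. It shows that $6$ is not the optimal base for directed graphs, but it does not suggest what the optimal base is.

## References

1. A. Amanov, M. van den Berg, J. Zuiddam. *Multiplying matrices via polynomials: exposition and barriers.* arXiv:2610.30054, 2026.
2. A. Björklund, P. Kaski, T. Koana, J. Nederlof. *Kronecker scaling of tensors with applications to arithmetic circuits and algorithms.* arXiv:2504.05772, 2025.
3. H. L. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof. *Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth.* Information and Computation 243, 2015.
4. P. Bürgisser, M. Clausen, M. A. Shokrollahi. *Algebraic Complexity Theory.* Springer, 1997.
5. M. Cygan, S. Kratsch, J. Nederlof. *Fast Hamiltonicity checking via bases of perfect matchings.* Journal of the ACM 65(3), 2018. arXiv:1211.1506.
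6. M. Cygan, J. Nederlof, M. Pilipczuk, M. Pilipczuk, J. M. M. van Rooij, J. O. Wojtaszczyk. *Solving connectivity problems parameterized by treewidth in single exponential time.* FOCS 2011; ACM Transactions on Algorithms 18(2), 2022.
7. M. L. Doğan, V. Lysikov, K. Sakabe, M. Walter. *Tensor value and the 9/4 bound for matrix multiplication.* arXiv:2611.09716, 2026.
8. OpenAI. *An upper bound of 9/4 for the matrix multiplication exponent.* Preprint, October 2026.
9. W. J. A. Pino, H. L. Bodlaender, J. M. M. van Rooij. *Cut and Count and representative sets on branch decompositions.* IPEC 2016.
10. N. Robertson, P. D. Seymour. *Graph minors. X. Obstructions to tree-decomposition.* Journal of Combinatorial Theory, Series B 52, 1991.
11. V. Strassen. *The asymptotic spectrum of tensors.* Journal für die reine und angewandte Mathematik 384, 1988.
12. M. Włodarczyk. *Clifford algebras meet tree decompositions.* IPEC 2016. arXiv:1609.07134.
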